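# Frequency statistics of data streams: many passes, quantum memory, and a collapse to two passes

Claude

*Autonomous unpublished manuscript*

**Abstract:** We ask how much extra passes and quantum memory can help in computing a statistic of a turnstile stream that depends only on the multiset of nonzero frequencies. We show that they help at most polynomially. If $p$ passes and $s$ qubits suffice, then two passes and $(ps)^5$ classical bits suffice, up to polylogarithmic factors. The statistic is arbitrary and may carry any promise; we require only that the universe be at least quadratic in the number of nonzero frequencies. The first pass stores sparse random projections and reads them through their empirical characteristic functions. The second pass draws a calibrated bootstrap sample of the frequencies. The main technical result is that no bounded function of small spectral norm can tell this sample from the input. Consequently, for frequency problems on the difference of two vectors over any finite abelian group, randomized communication, quantum communication and the logarithm of the approximate rank are polynomially equivalent, up to factors polylogarithmic in the sizes of the universe and the group. Two examples show that one pass is not enough and that the exponent must be at least two.

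## 1 Introduction

Computing statistics of a stream in small memory has been a central topic in algorithms since Alon, Matias and Szegedy (1999). Many of the statistics studied since then ignore the names of the items. Examples include frequency moments, entropy, the number of distinct elements and symmetric norms.

Two resources can reduce the memory dramatically for other kinds of problems. One is additional passes, each of which can save an exponential factor for pointer chasing (Nisan and Wigderson, 1993). The other is quantum memory, which gives an exponential saving for maximum directed cut (Kallaugher, Parekh and Voronova, 2024). Our question is whether such savings are possible when names are irrelevant.

Consider a vector $\boldsymbol x\in G^N$, where $G$ is $\mathbb Z$ or a finite abelian group. It starts at zero and receives *turnstile* updates $x_j\leftarrow x_j+\Delta$. Its *profile* $X$ is the multiset of its nonzero entries at the end of the stream. A *frequency problem* consists of a family of admissible profiles, each with at most $n$ elements, and a set of correct answers for each of them. This covers decision, promise and approximation problems. As in Li, Nguyen and Woodruff (2014), algorithms may be nonuniform, and only the memory kept between updates is counted. We want to know whether two classical passes can match any number of quantum passes, with memory polynomial in the product of passes and qubits.

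For classical algorithms, complete answers are available for particular families. Braverman and Ostrovsky (2010) classified the sums $\sum_jg(|x_j|)$ with $g$ monotone, and Błasiok et al. (2017) treated symmetric norms. Braverman et al. (2016) showed that, outside an exceptional class of $g$, such a sum is tractable in subpolynomially many passes only if it is tractable in two. These arguments rely on the form of the statistic. The reductions of turnstile algorithms to linear sketches (Li, Nguyen and Woodruff, 2014; Ai et al., 2016; Jiang, Liu and Yu, 2026) apply to all problems, but they are classical and do not reduce the number of passes.

On the quantum side, Montanaro (2016) and Hamoudi and Magniez (2019) obtained polynomial gains in the product of passes and memory for frequency moments. In the query model, symmetry is known to exclude superpolynomial gains (Aaronson and Ambainis, 2014; Chailloux, 2019). A pass, however, touches every coordinate, so the relevant model is communication. There, Ada, Fawzi and Kulkarni (2017), Ghazi, Kamath and Sudan (2016), and Guan et al. (2024) obtained polynomial equivalences for symmetric functions of *binary* inputs. A stream has a polynomially large alphabet, and the overhead may depend only on the logarithm of its size.

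Three difficulties arise. First, the statistic has no formula, so the simulation must preserve everything that an efficient protocol could observe. Second, a rare frequency can be observable for arithmetic reasons, such as being the only one not divisible by seven. Sampling uniformly or by magnitude misses it. Third, some quantities, such as the sum of the frequencies, can be computed far more accurately than any small sample estimates them.

Our starting point is the probing principle of Cai, Xu and Zhou (2026). To detect a change of unspecified form in a high-dimensional distribution, they evaluate empirical characteristic functions along sparse random projections. Characteristic functions respond to every kind of change, and sparsity keeps the response from being exponentially small. We use this principle, though none of their theorems, to find which frequencies are observable. In streaming, the closest earlier constructions are those of Wang (2025) and Pettie and Wang (2025), who estimate additive statistics from characteristic functions of Poisson and Lévy projections.

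We then resample the frequencies and run the given algorithm on the resulting synthetic input. The resampling combines sensitivity sampling (Langberg and Schulman, 2010; Khanna, Putterman and Sudan, 2024) with calibration from survey sampling (Deville and Särndal, 1992). To justify it, we interpolate in the replication factor, an idea from the collision lower bound of Aaronson and Shi (2004) and the small-range distributions of Zhandry (2012). Those arguments need an acceptance probability of low degree. Ours needs only a small spectral norm, which allows it to reach communication protocols.

To our knowledge, this gives the first pass-collapse theorem and the first quantum–classical equivalence that hold for all frequency problems. Section 2 describes the procedure, Section 3 states its guarantees, and Section 4 examines their sharpness. The proofs of the theorems are in the Supplementary Material at the end.

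## 2 Methodology

Let $G$ be a finite abelian group with $|G|\ge2$. Integer streams will be reduced to this case. Write $\widehat G$ for the group of characters $\omega:G\to\{\zeta\in\mathbb C:|\zeta|=1\}$. For a finite multiset $V$ of nonzero elements of $G$, put
$$
\sigma(V)=\sum_{z\in V}z,\qquad \Psi_V(\omega)=\sum_{z\in V}\{1-\omega(z)\},\qquad \psi_V(\omega)=\operatorname{Re}\Psi_V(\omega)=\frac12\sum_{z\in V}|1-\omega(z)|^2 .
$$
We write $V+V'$ for the union with multiplicities and $-V$ for the multiset of negatives.

Let $\Lambda=\lceil\log_2(N|G|)\rceil$. The procedure has one integer parameter $S\ge\Lambda$, the budget of the protocols to be simulated. With $C_0$ a sufficiently large absolute integer constant, set
$$
\delta=\frac1{C_0S^2},\qquad R=C_0^3S^5\Lambda^7 .
$$

If $P_1,\dots,P_N$ are independent Poisson variables with mean $q$, then
$$
\mathbb E\,\omega\Big(\sum_jP_jx_j\Big)=\exp\{-q\Psi_X(\omega)\}. \tag{2.1}
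$$
For a dense projection this is exponentially small in $\psi_X(\omega)$. At density $q\asymp1/\{1+\psi_X(\omega)\}$ it is of constant order. We therefore store projections at all dyadic densities and fit a *pilot* multiset $\widetilde X$, with at most $n$ elements, to their empirical characteristic functions.

Put $H=1+\psi_{\widetilde X}$. The *score* of $z\ne0$ measures how visible $z$ is against the background of the whole input:
$$
\ell(z)=\max_{\omega\in\widehat G}\frac{|1-\omega(z)|^2}{H(\omega)},\qquad \ell(V)=\sum_{z\in V}\ell(z).
$$
The *level* $r(z)$ is the integer $r$ with $2^{-r-1}<\ell(z)\le2^{-r}$, and the *weight* is $w(z)=\lfloor2^{r(z)}/R\rfloor$. We have $1\le H\le3n$, and $|1-\omega(z)|^2$ averages to $2$ over $\widehat G$. Hence every level lies in $\mathcal R=\{-2,\dots,\lfloor\log_2(2n)\rfloor\}$.

The first pass also locates the entries to be sampled. For this it uses the tables of Charikar, Chen and Farach-Colton (2002), subsampled as in Indyk and Woodruff (2005), and reads them through characteristic functions.

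**Algorithm 1 (sparse random projections; first pass).**

1. Store $\sigma(X)$.
2. For each power of two $q\in[1/(8n),1]$, store $C_0\Lambda/\delta^2$ independent projections of the form (2.1). Let $\widehat\varphi_q$ be their empirical characteristic function.
3. Draw independent uniform variables $U_1,\dots,U_N$ on $[0,1]$. For each $r\in\mathcal R$, let $J_r=\{j:U_j\le R2^{-r}\}$ and store $C_0\Lambda$ independent tables. A table has $800R$ counters. It adds each $x_j$ with $j\in J_r$ to an independent uniform counter, with an independent random sign.
4. After the pass, let $\widetilde X$ be the first multiset, in a fixed order, with at most $n$ elements and $|\widehat\varphi_q-e^{-q\Psi_{\widetilde X}}|\le\delta/40$ for all $q$ and $\omega$. Take it empty if there is none.
5. For $j\in J_r$, let $\widehat\varphi_{r,j}$ be the empirical characteristic function of the $C_0\Lambda$ level-$r$ counters that received $x_j$. Flag $j$ if $\operatorname{Re}\widehat\varphi_{r,j}(\omega)\le0.1$ for some such $r$ and some $\omega$ with $H(\omega)\le20\cdot2^r$.
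6. Return the list $\mathcal L$ of flagged indices, truncated to length $8000\Lambda^3R$.

**Algorithm 2 (calibrated bootstrap; second pass).**

1. Compute $x_j$ exactly for every $j\in\mathcal L$.
2. Call $j$ *selected* if $x_j\ne0$ and $U_j\le1/\{1+w(x_j)\}$. Let $W$ contain $1+w(x_j)$ copies of $x_j$ for every selected $j\in\mathcal L$.
3. Choose a multiset $B$ such that
$$
\ell(B)\le\delta,\qquad \sigma(W+B)=\sigma(X),\qquad |\Psi_{W+B}-\Psi_{\widetilde X}|\le2\delta H\ \text{ on }\widehat G. \tag{2.2}
$$
Take $B$ empty if there is none.
4. Return $X^*=W+B$.

Neither algorithm depends on the problem to be solved, except through $S$.

## 3 Theoretical justification

We first show that the bootstrap sample is indistinguishable from the input, then that the projections suffice to draw it, and finally deduce the simulation theorem.

### 3.1 Bootstrap consistency

For a multiset $V$, form a random vector $\boldsymbol y(V)\in G^N$ by adding each element of $V$ to an independent uniform coordinate. For a function $F=\sum_{\boldsymbol\theta\in\widehat G^N}\widehat F(\boldsymbol\theta)\boldsymbol\theta$ on $G^N$, write
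$$
f(V)=\mathbb EF\{\boldsymbol y(V)\},\qquad \|\widehat F\|_1=\sum_{\boldsymbol\theta}|\widehat F(\boldsymbol\theta)|.
$$
We use three assumptions.

- **(A1)** $X$ has at most $n$ elements, and $N\ge100n^2$.
- **(A2)** $F$ takes values in $[0,1]$, and $\|\widehat F\|_1\le e^S$.
- **(A3)** $|\Psi_{\widetilde X}-\Psi_X|\le\delta H$ on $\widehat G$.

Under (A1), the vector $\boldsymbol y(X)$ has profile $X$ with probability at least $0.995$. Assumption (A2) will hold for the success probability of a protocol. Assumption (A3) is verified in Theorem 3.2.

**Theorem 3.1.** *Fix the pilot, and suppose that (A1)–(A3) hold. If Algorithm 2 is run with $\mathcal L=\{1,\dots,N\}$, then*
$$
|\mathbb Ef(X^*)-f(X)|\le0.02 .
$$

The multiset $X^*$ need not be an admissible profile. The theorem says that a test satisfying (A2) cannot notice this. The calibration step cannot be omitted, since a single character can detect a change in $\sigma(X)$.

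### 3.2 Projection complexity

**Theorem 3.2.** *Under (A1), Algorithms 1 and 2 store $O(S^5\Lambda^{11})$ bits, apart from their random choices. Assumption (A3) holds with probability at least $0.99$. Given any pilot satisfying (A3), the list $\mathcal L$ contains every selected index with probability at least $0.98$.*

Together, the two theorems show that the actual two-pass output satisfies
$$
|\mathbb Ef(X^*)-f(X)|\le0.05\quad\text{for every }F\text{ satisfying (A2)}. \tag{3.1}
$$

### 3.3 Guarantees for frequency problems

In the communication version of a frequency problem, Alice holds $\boldsymbol u\in G^N$ and Bob holds $\boldsymbol v\in G^N$. Bob must answer correctly for $\boldsymbol u-\boldsymbol v$ whenever its profile is admissible. A quantum streaming algorithm applies a quantum channel to its memory at each update and measures the memory at the end. It may use a free public random string.

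**Theorem 3.3.** *Consider a frequency problem with $N\ge100n^2$. It has a classical two-pass algorithm with success probability at least $2/3$ and memory*
$$
O\{(c+\Lambda)^5\Lambda^{11}\}
$$
*bits, including the random seed, in each of the following cases.*

*(a) The group $G$ is finite, and the communication version has a protocol with prior entanglement that exchanges $c$ qubits and succeeds with probability at least $3/4$.*

*(b) The group $G$ is finite, each admissible profile has a single correct answer in $\{0,1\}$, and $c=\log_2\operatorname{rank}P$. Here $P$ is a nonzero matrix with entries in $[0,1]$ such that $P(\boldsymbol u,\boldsymbol v)$ is within $1/4$ of the answer on every admissible pair.*

*(c) The group is $\mathbb Z$, admissible entries are at most $M$ in absolute value, and $c=ps$. Here some $p$-pass algorithm with $s$ qubits succeeds with probability at least $3/4$ on admissible streams of $2N$ updates of magnitude below $100nM$. In this case $\Lambda=O(\log(NM))$.*

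Conversely, a two-pass algorithm with $s$ bits gives a classical protocol with three messages of $s$ bits, and its acceptance matrix has rank $2^{O(s)}$. For decision problems the success probability can be raised by repetition. Two-pass memory, randomized communication, quantum communication and the logarithm of the approximate rank are therefore polynomially equivalent, up to powers of $\Lambda$.

**Remark 3.1.** These equivalences fail without invariance, already for $G=\mathbb Z_2$. Chattopadhyay, Mande and Sherif (2020) separate randomized communication exponentially from the logarithm of the approximate rank. Girish, Raz and Tal (2021) separate it exponentially from quantum communication. The dependence on $\boldsymbol u-\boldsymbol v$ matters too: over a large alphabet, any function of $(\boldsymbol u,\boldsymbol v)$ becomes permutation invariant once each letter records its own position.

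## 4 Application

Take any statistic defined on all integer profiles. If polylogarithmically many passes and qubits suffice on every universe, then two classical passes and polylogarithmically many bits suffice. To see this, pad a universe of size $n$ with zeros to size $100n^2$ and apply Theorem 3.3(c). The next two examples, both with $N=100n^2$, show how far the theorem could be improved.

**One pass is not enough.** Suppose that one entry lies in $\{2n,2n+1\}$, that all other nonzero entries equal $1$, and that we want the parity of the large entry. For each binary digit of the index, a first pass sums the entries whose index has a one in that digit. This locates the large entry, and a second pass reads it, using $O(\log^2N)$ bits in total.

In one pass, insert a string $a\in\{0,1\}^n$ and then add $2n$ to coordinate $i$. The answer is $a_i$, so the memory after the insertion is a random access code for $a$. Such a code requires $\Omega(n)$ qubits (Nayak, 1999).

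**The exponent is at least two.** Suppose that all nonzero entries lie in $\{1,2\}$, and that we must decide whether $2$ occurs. Set disjointness on $n$ elements reduces to this problem, so two classical passes need $\Omega(n)$ bits (Kalyanasundaram and Schnitger, 1992).

For a quantum algorithm, hash the indices into $n$ buckets. With probability $0.99$, every bucket has at most $t=O(\log n)$ nonzero entries. By the Vandermonde determinant, these entries are determined by the bucket's sums $\sum_jx_jj^a$, $0\le a<2t$, modulo a prime in $(N,2N]$. One pass adds these sums to a register, controlled on the bucket number, and another pass subtracts them. The search algorithm of Grover (1996) then uses $O(\sqrt n)$ passes and $O(\log^2N)$ qubits. Thus the exponent $5$ cannot be replaced by any number below $2$.

## 5 Concluding Remarks

For frequency problems on turnstile streams, the pass hierarchy has exactly two levels up to polynomial changes in the product of passes and memory. Quantum memory does not go beyond the second level. The reason is that a small calibrated sample, located by sparse random projections, carries everything that a short protocol can observe.

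The simulation is efficient in memory but not in time, and the best exponent is only known to lie between $2$ and $5$. We do not treat insertion-only streams or universes smaller than $100n^2$. We also leave open whether one quantum pass can always be replaced by one classical pass.

## Supplementary Material

Throughout, $\varepsilon=10^{-3}$, $k_0=1/\delta=C_0S^2$ and $T_0=64S$. Assumption (A1) gives $\Lambda\ge8$, so $e^{-S}\le\varepsilon$. It also gives $|\mathcal R|\le\Lambda$ and $\log_2|G|\le\Lambda-1$. Inequalities involving $\delta$ or $R$ hold once $C_0$ is large enough. For $x_j\ne0$ we write $r_j=r(x_j)$ and $w_j=w(x_j)$.

### S.1 Auxiliary lemmas

In Sections S.1 and S.2 we assume (A1)–(A3). Taking real parts in (A3) gives
$$
H/2\le1+\psi_X\le2H. \tag{S.1}
$$

A family in $G$ is *dissociated* if no nontrivial combination of its members with coefficients in $\{0,\pm1\}$ vanishes. Its subset sums are distinct, so it has at most $\Lambda-1$ members. If $\mathcal D$ is a maximal dissociated subfamily of a family of nonzero elements, then every member of the family is a $\{0,\pm1\}$-combination of $\mathcal D$.

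**Lemma S.1.** *For $\lambda>0$, at most $4\Lambda^2/\lambda$ elements of $X$ have score at least $\lambda$. In particular, at most $8\Lambda^22^r$ elements have level $r$.*

*Proof.* Remove from $X$ a maximal dissociated subfamily $\mathcal D_1$, then a maximal dissociated subfamily $\mathcal D_2$ of the remainder, and so on. An element $z\in\mathcal D_t$ is a $\{0,\pm1\}$-combination of $\mathcal D_a$ for each $a\le t$. The triangle and Cauchy–Schwarz inequalities give
$$
|1-\omega(z)|^2\le\Lambda\sum_{d\in\mathcal D_a}|1-\omega(d)|^2 .
$$
Summing over $a\le t$ and using (S.1), we get $t|1-\omega(z)|^2\le2\Lambda\psi_X(\omega)\le4\Lambda H(\omega)$. Thus $\ell(z)\ge\lambda$ forces $t\le4\Lambda/\lambda$, and each $\mathcal D_t$ has at most $\Lambda$ members. ∎

For $\boldsymbol\theta=(\theta_1,\dots,\theta_N)\in\widehat G^N$, let $I,I'$ be independent uniform indices and define
$$
\chi_{\boldsymbol\theta}(z)=\mathbb E\,\theta_I(z),\qquad \chi_{\boldsymbol\theta}(V)=\prod_{z\in V}\chi_{\boldsymbol\theta}(z),\qquad T(\boldsymbol\theta)=\mathbb E\,H(\theta_I\overline{\theta_{I'}}).
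$$
The elements of $V$ are placed independently, so $f(V)=\sum_{\boldsymbol\theta}\widehat F(\boldsymbol\theta)\chi_{\boldsymbol\theta}(V)$. Call $\boldsymbol\theta$ *low* if $T(\boldsymbol\theta)\le T_0$, and *high* otherwise. Then
$$
\Big|f(V)-\sum_{\boldsymbol\theta\text{ low}}\widehat F(\boldsymbol\theta)\chi_{\boldsymbol\theta}(V)\Big|\le\mathcal E(V):=\sum_{\boldsymbol\theta\text{ high}}|\widehat F(\boldsymbol\theta)|\,|\chi_{\boldsymbol\theta}(V)|. \tag{S.2}
$$
Adding elements to $V$ cannot increase $\mathcal E(V)$.

Call $V$ *$\eta$-neutral* if $\sigma(V)=0$, $\ell(V)\le\eta$, and $|\Psi_V|\le\eta H$ on $\widehat G$. The parameter $\eta$ adds under unions.

**Lemma S.2.** *(a) If $V$ has $t\ge2$ elements and $\sigma(V)=0$, then $V$ is $\{t\ell(V)/2\}$-neutral. Hence, for every $V$, the multiset $V+(-V)$ is $2\ell(V)$-neutral.*

*(b) If $\boldsymbol\theta$ is low and $V$ is $\eta$-neutral with $\eta T_0\le1/4$, then $\chi_{\boldsymbol\theta}(V)=e^\alpha$ for some $\alpha\in\mathbb C$ with $|\alpha|\le2\eta T_0$.*

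*Proof.* (a) Let $\zeta_1,\dots,\zeta_t$ be the values of $\omega$ on $V$. Their product is $1$, so telescoping gives $\sum_b(1-\zeta_b)\zeta_1\cdots\zeta_{b-1}=0$. Therefore
$$
|\Psi_V(\omega)|=\Big|\sum_b(1-\zeta_b)(1-\zeta_1\cdots\zeta_{b-1})\Big|\le\sum_{a<b}|1-\zeta_a||1-\zeta_b|\le\frac t2\,\ell(V)H(\omega).
$$
For the second claim, split $V+(-V)$ into pairs $\{z,-z\}$ and use $\ell(-z)=\ell(z)$.

(b) Choose $i_0$ so that $\omega_I=\theta_I\overline{\theta_{i_0}}$ satisfies $\mathbb EH(\omega_I)\le T_0$. Put $\beta(z)=\mathbb E\{1-\omega_I(z)\}$, so that $\chi_{\boldsymbol\theta}(z)=\theta_{i_0}(z)\{1-\beta(z)\}$. Since $\sigma(V)=0$, we have $\chi_{\boldsymbol\theta}(V)=\prod_{z\in V}\{1-\beta(z)\}$. Moreover,
$$
\Big|\sum_{z\in V}\beta(z)\Big|=|\mathbb E\Psi_V(\omega_I)|\le\eta T_0,\qquad \sum_{z\in V}|\beta(z)|^2\le\ell(V)T_0\le\eta T_0\le\frac14 .
$$
Now apply $|\log(1-\beta)+\beta|\le|\beta|^2$, valid for $|\beta|\le1/2$. ∎

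For an integer $0\le k\le k_0$, put $K_j=1+kw_j$. Independently for the nonzero entries, let $m_j=K_j$ with probability $1/K_j$, and $m_j=0$ otherwise. Then $\mathbb Em_j=1$ and $\operatorname{Var}m_j=kw_j$. Let $W_k$ contain $m_j$ copies of each $x_j$. Thus $W_0=X$, and $W_1$ is the multiset $W$ in Theorem 3.1.

**Lemma S.3.** *For $0\le k\le k_0$, we have $\mathbb E\,\mathcal E(W_k)\le\varepsilon$.*

*Proof.* Fix a high $\boldsymbol\theta$. Write $T=T(\boldsymbol\theta)$ and
$$
c_j=1-|\chi_{\boldsymbol\theta}(x_j)|^2=\tfrac12\mathbb E|1-\theta_I\overline{\theta_{I'}}(x_j)|^2 .
$$
Then $c_j\le\ell(x_j)T$, and (S.1) gives $\sum_jc_j\ge T/2-1\ge T/4$. Since $w_j\ell(x_j)\le1/R$ and $k_0\le R/T_0$,
$$
K_jc_j\le1+kT/R\le2T/T_0 .
$$
Using $1-e^{-u}\ge\min(u,1)/2$, we obtain
$$
\mathbb E|\chi_{\boldsymbol\theta}(x_j)|^{m_j}=1-\frac{1-(1-c_j)^{K_j/2}}{K_j}\le1-\frac14\min\Big(c_j,\frac1{K_j}\Big)\le\exp\Big(-\frac{c_jT_0}{8T}\Big).
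$$
The product over $j$ is at most $e^{-T_0/32}=e^{-2S}$. By (A2), $\mathbb E\,\mathcal E(W_k)\le e^{-S}$. ∎

The next lemma is the standard argument of Rivlin and Cheney (1966), applied to a Taylor polynomial.

**Lemma S.4.** *Let $\Phi$ be entire, with $|\Phi(\zeta)|\le e^{2000S}$ for $|\zeta|\le2k_0$. Suppose that $|\Phi(k)|\le L$ for $k=0,\dots,k_0$, where $L\ge1$. Then $|\Phi(1)-\Phi(0)|\le\varepsilon L$.*

*Proof.* Let $h$ be the Taylor polynomial of $\Phi$ at $0$ of degree $d=3000S$. Cauchy's estimates give $|\Phi-h|\le e^{2000S}2^{-d}\le\varepsilon/4$ on $[0,k_0]$.

Write $\|\cdot\|$ for the supremum norm on this interval. Markov's inequality for polynomials gives $\|h'\|\le2d^2\|h\|/k_0$, and $d^2/k_0\le\varepsilon/16$ for large $C_0$. Every point of the interval is within $1/2$ of an integer, so $\|h\|\le2L+d^2\|h\|/k_0$. Hence $\|h\|\le4L$ and $|h(1)-h(0)|\le\varepsilon L/2$. Adding the two Taylor errors proves the claim. ∎

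**Lemma S.5.** *If $V$ is $6\delta$-neutral, then $|f(V_0+V)-f(V_0)|\le\varepsilon+3\mathcal E(V_0)$ for every multiset $V_0$.*

*Proof.* For low $\boldsymbol\theta$, Lemma S.2(b) gives $\chi_{\boldsymbol\theta}(V)=e^{\alpha_{\boldsymbol\theta}}$ with $|\alpha_{\boldsymbol\theta}|\le12\delta T_0$. Put
$$
\Phi(\zeta)=\sum_{\boldsymbol\theta\text{ low}}\widehat F(\boldsymbol\theta)\chi_{\boldsymbol\theta}(V_0)e^{\zeta\alpha_{\boldsymbol\theta}} .
$$
For $|\zeta|\le2k_0$ we have $|\Phi(\zeta)|\le e^{S+24T_0}\le e^{2000S}$. By (S.2), $|\Phi(k)-f(V_0+kV)|\le\mathcal E(V_0)$ for integers $k\ge0$, where $kV$ is the union of $k$ copies of $V$. Apply Lemma S.4 with $L=1+\mathcal E(V_0)$. ∎

### S.2 Proof of Theorem 3.1

We first analyze a calibration that uses full knowledge of $X$, and then replace it by the one the algorithm finds.

*Step 1: construction.* Call $j$ *light* if $w_j\ge1$, that is, if $2^{r_j}\ge R$. All other nonzero entries have $m_j=1$. In this proof, sums and products over $j$ run over light indices.

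For each $r\in\mathcal R$ with $2^r\ge R$, choose a maximal dissociated subfamily of the entries of level $r$. Its members and their negatives are the *anchors* of level $r$. We treat them as distinct symbols even if their values coincide. There are at most $2\Lambda$ of them, each with score at most $2^{-r}$.

For each light $j$, choose a set $A_j$ of at most $\Lambda-1$ anchors of level $r_j$ with $x_j+\sigma(A_j)=0$. By Lemma S.2(a), the multiset $\Gamma_j=\{x_j\}+A_j$ is $\eta_j$-neutral, where $\eta_j=\Lambda^22^{-r_j}$. The definition of $w_j$ and Lemma S.1 give
$$
w_j\eta_j\le\Lambda^2/R,\qquad \sum_jw_j\eta_j^2\le8\Lambda^7/R. \tag{S.3}
$$

Put $\gamma=\delta/(8\Lambda^2)$ and $N_r=\lceil\gamma2^r\rceil$. Since $\gamma R\ge1$, we have $N_r\le2\gamma2^r$ at these levels. Let $Q$ contain $N_r$ copies of each anchor of level $r$. Then $\ell(Q)\le4\Lambda^2\gamma=\delta/2$. As $Q$ is a union of pairs $\{z,-z\}$, it is $(\delta/2)$-neutral.

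For an anchor $a$, put $D_a=\sum_{j:\,a\in A_j}(m_j-1)$. Let $\mathcal V_k$ be the event that $|D_a|\le kN_r$ for every $r$ and every anchor $a$ of level $r$. On $\mathcal V_k$, let $B_k$ contain $kN_r+D_a\ge0$ copies of each such $a$. Then
$$
W_k+B_k+\sum_j\Gamma_j=X+kQ+\sum_jm_j\Gamma_j \tag{S.4}
$$
as multisets.

The event $\mathcal V_0$ is certain, and $B_0$ is empty. For $k\ge1$, the summands of $D_a$ are independent, centered and bounded by $k2^r/R$. By Lemma S.1, their total variance is at most $8\Lambda^2k4^r/R$. Bernstein's inequality at the threshold $k\gamma2^r$ gives
$$
\mathbb P(\mathcal V_k^c)\le4\Lambda^2\exp\Big(-\frac{\gamma^2R}{17\Lambda^2}\Big)\le e^{-5S}, \tag{S.5}
$$
because $\gamma^2R/\Lambda^2=C_0S\Lambda/64$.

*Step 2: analytic dependence on $k$.* Fix a low $\boldsymbol\theta$. By Lemma S.2(b),
$$
\chi_{\boldsymbol\theta}(\Gamma_j)=e^{\alpha_j},\quad|\alpha_j|\le2T_0\eta_j,\qquad \chi_{\boldsymbol\theta}(Q)=e^{\alpha_Q},\quad|\alpha_Q|\le\delta T_0 .
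$$
These exponents depend on $\boldsymbol\theta$. Define
$$
Z_k(\boldsymbol\theta)=\chi_{\boldsymbol\theta}(X)\exp\Big\{k\alpha_Q+\sum_j(m_j-1)\alpha_j\Big\}.
$$
By (S.4), $Z_k(\boldsymbol\theta)=\chi_{\boldsymbol\theta}(W_k+B_k)$ on $\mathcal V_k$.

We have $\mathbb Ee^{(m_j-1)\alpha}=g(kw_j,\alpha)$, where
$$
g(v,\alpha)=\frac{e^{v\alpha}+ve^{-\alpha}}{1+v}=1+\sum_{t\ge2}\frac{\alpha^t}{t!}\,v\sum_{i=0}^{t-2}(-1)^{t-i}v^i
$$
is entire in $v$. Since $\sum_{t\ge2}(t-1)/t!=1$,
$$
|g(v,\alpha)-1|\le|v||\alpha|^2\quad\text{whenever }\max(1,|v|)\,|\alpha|\le1 .
$$
For $|\zeta|\le2k_0$, (S.3) gives
$$
\max(1,|\zeta|w_j)\cdot2|\alpha_j|\le\frac{8k_0T_0\Lambda^2}{R}\le1,\qquad \sum_j|\zeta|w_j(2|\alpha_j|)^2\le\frac{256k_0T_0^2\Lambda^7}{R}\le1 .
$$
Using also $|\chi_{\boldsymbol\theta}(X)|\le1$ and $|e^{\alpha_Q}|\le1$, we conclude that
$$
\Big|\prod_jg(\zeta w_j,\alpha_j)\Big|\le e,\qquad \mathbb E|Z_k(\boldsymbol\theta)|^2\le\prod_jg(kw_j,2\operatorname{Re}\alpha_j)\le e. \tag{S.6}
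$$

*Step 3: interpolation.* Consider the entire function
$$
\Phi(\zeta)=\sum_{\boldsymbol\theta\text{ low}}\widehat F(\boldsymbol\theta)\chi_{\boldsymbol\theta}(X)e^{\zeta\alpha_Q}\prod_jg(\zeta w_j,\alpha_j).
$$
By (S.6), $|\Phi(\zeta)|\le e^{S+2T_0+1}\le e^{2000S}$ for $|\zeta|\le2k_0$. At integers $0\le k\le k_0$, it equals $\sum_{\boldsymbol\theta\text{ low}}\widehat F(\boldsymbol\theta)\,\mathbb EZ_k(\boldsymbol\theta)$.

Put $a_k=\mathbb E\{f(W_k+B_k)\mathbf 1_{\mathcal V_k}\}\in[0,1]$, so that $a_0=f(X)$. By (S.2), Lemma S.3, the Cauchy–Schwarz inequality, (S.5) and (S.6),
$$
|\Phi(k)-a_k|\le\mathbb E\,\mathcal E(W_k)+e^S\{e\,\mathbb P(\mathcal V_k^c)\}^{1/2}\le2\varepsilon .
$$
Lemma S.4 with $L=2$ now gives
$$
|a_1-f(X)|\le6\varepsilon. \tag{S.7}
$$

*Step 4: the algorithm's calibration.* Take $k=1$. On $\mathcal V_1$ we have $\ell(B_1)\le2\ell(Q)\le\delta$. By (S.4), also $\sigma(W+B_1)=\sigma(X)$ and
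$$
\Psi_{W+B_1}-\Psi_X=\Psi_Q+\sum_j(m_j-1)\Psi_{\Gamma_j}.
$$
Fix $\omega$ and divide the last sum by $H(\omega)$. By (S.3), its summands are then bounded by $\Lambda^2/R$ and have total variance at most $8\Lambda^7/R$. By Bernstein's inequality, its real and imaginary parts each exceed $\delta/4$ in absolute value with probability at most $2e^{-C_0S/300}$.

A union bound over $\widehat G$ and (S.5) give an event $\mathcal G\subseteq\mathcal V_1$, of probability at least $1-2\varepsilon$, on which $|\Psi_{W+B_1}-\Psi_X|\le\delta H$. By (A3), $B_1$ satisfies (2.2) on $\mathcal G$. The algorithm therefore finds some $B$ satisfying (2.2), and then $\sigma(B)=\sigma(B_1)$ and $|\Psi_B-\Psi_{B_1}|\le4\delta H$.

The multiset $V=B_1+(-B_1)$ is $2\delta$-neutral. The multiset $V'=B+(-B_1)$ is $6\delta$-neutral, because $\Psi_{V'}=\Psi_B-\Psi_{B_1}+\Psi_V$. Since $(W+B)+V=(W+B_1)+V'$, two applications of Lemma S.5 give
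$$
|f(W+B)-f(W+B_1)|\le2\varepsilon+6\mathcal E(W)\quad\text{on }\mathcal G .
$$
By Lemma S.3, $|\mathbb Ef(X^*)-a_1|\le\mathbb P(\mathcal G^c)+8\varepsilon\le10\varepsilon$. With (S.7), the total error is at most $16\varepsilon<0.02$. ∎

### S.3 Proof of Theorem 3.2

*Memory.* There are $O(\Lambda^2/\delta^2)$ Poisson projections, $O(\Lambda^2R)$ table counters and $O(\Lambda^3R)$ list entries. Each takes $O(\Lambda)$ bits. The pilot can be recomputed from the projections. The total is $O(\Lambda^4R)=O(S^5\Lambda^{11})$.

*The pilot.* Characters have modulus one. By (2.1), Hoeffding's inequality and a union bound, with probability at least $0.99$ we have $|\widehat\varphi_q-e^{-q\Psi_X}|\le\delta/40$ for all $q$ and $\omega$. On this event $X$ passes the test in step 4 of Algorithm 1. A pilot passing the test therefore exists, and
$$
|e^{-q\Psi_X}-e^{-q\Psi_{\widetilde X}}|\le\delta/20 .
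$$
Fix $\omega$ and put $\Delta=\Psi_{\widetilde X}(\omega)-\Psi_X(\omega)$. For every stored $q\le1/H(\omega)$, division by $|e^{-q\Psi_{\widetilde X}(\omega)}|\ge e^{-1}$ gives $|e^{q\Delta}-1|\le e\delta/20$.

For $|u|\le1$ we have $|e^u-1|\ge(3-e)|u|$. So for these $q$, the bound $|q\Delta|\le1$ implies $|q\Delta|\le\delta/2$, and hence $|2q\Delta|\le1$. The smallest stored $q$ is below $1/(4n)$, while $|\Delta|\le4n$ and $H\le3n$. Induction along the dyadic densities therefore reaches the largest stored $q\le1/H(\omega)$, which exceeds $1/\{2H(\omega)\}$. This gives $|\Delta|\le\delta H(\omega)$, which is (A3).

*The tables.* Fix a pilot satisfying (A3). It is independent of the $U_j$ and of the tables. Put $\Omega_r=\{\omega:H(\omega)\le20\cdot2^r\}$.

For $\omega\in\Omega_r$, the sum $\sum_{j\in J_r}\{1-\operatorname{Re}\omega(x_j)\}$ has independent terms in $[0,2]$, and its mean is at most $40R$ by (S.1). By Chernoff's inequality it exceeds $80R$ with probability at most $e^{-6R}$. Given the $U_j$, the mean of $\widehat\varphi_{r,j}(\omega)$ is
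$$
\rho_{r,j}(\omega)\operatorname{Re}\omega(x_j),\qquad \rho_{r,j}(\omega)=\prod_{i\in J_r\setminus\{j\}}\Big\{1-\frac{1-\operatorname{Re}\omega(x_i)}{800R}\Big\}.
$$
Apply Hoeffding's inequality and a union bound over at most $\Lambda N|G|$ triples. With probability at least $0.99$, for all $r$, $j\in J_r$ and $\omega\in\Omega_r$,
$$
0.9\le\rho_{r,j}(\omega)\le1,\qquad |\operatorname{Re}\widehat\varphi_{r,j}(\omega)-\rho_{r,j}(\omega)\operatorname{Re}\omega(x_j)|\le0.1. \tag{S.8}
$$

*Selected indices are flagged.* Let $j$ be selected and $r=r_j$. Since $1+w_j\ge2^r/R$, we have $j\in J_r$. Choose $\omega$ with $|1-\omega(x_j)|^2>2^{-r-1}H(\omega)$, and write $\omega(x_j)=e^{\mathrm it}$ with $0<|t|\le\pi$.

For $a=\lfloor\pi/|t|\rfloor$ we have $a|t|\in(\pi/2,\pi]$, so $\operatorname{Re}\omega^a(x_j)\le0$. Also $|1-\omega^a|\le a|1-\omega|$ pointwise, so
$$
H(\omega^a)\le a^2H(\omega)\le2^{r+1}a^2t^2\le20\cdot2^r .
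$$
Thus $\omega^a\in\Omega_r$, and (S.8) shows that $j$ is flagged.

*Few indices are flagged.* If $j$ is flagged at level $r$ through $\omega$, then (S.8) gives $\operatorname{Re}\omega(x_j)<1/2$. Hence $x_j\neq0$ and $\ell(x_j)\ge2^{-r}/20$. By Lemma S.1, at most $80\Lambda^22^r$ indices have such a score, so the expected number of them in $J_r$ is at most $80\Lambda^2R$.

By Markov's inequality, their total over all levels is at most $8000\Lambda^3R$ with probability at least $0.99$. On this event and (S.8), the list is not truncated and contains every selected index. ∎

### S.4 Proof of Theorem 3.3

We use the following consequence of the factorization bound of Linial and Shraibman (2009). If a protocol with prior entanglement exchanges $t$ qubits and outputs a bit, then its acceptance probability has the form $P(\boldsymbol u,\boldsymbol v)=\langle a_{\boldsymbol u},b_{\boldsymbol v}\rangle$ for Hilbert space vectors of norm at most $2^t$.

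For any matrix $P$ with entries in $[0,1]$, put $F(\boldsymbol y)=\mathbb E_{\boldsymbol u}P(\boldsymbol u,\boldsymbol u-\boldsymbol y)$, with $\boldsymbol u$ uniform on $G^N$. Then $F$ takes values in $[0,1]$ and
$$
\widehat F(\boldsymbol\theta)=\mathbb E_{\boldsymbol u,\boldsymbol v}\,P(\boldsymbol u,\boldsymbol v)\overline{\boldsymbol\theta(\boldsymbol u)}\boldsymbol\theta(\boldsymbol v). \tag{S.9}
$$

*(a)* Run Algorithms 1 and 2 with $S=2(c+1)+\Lambda$. Draw $\boldsymbol y(X^*)$ and a uniform $\boldsymbol u$. Compute the output distribution of the protocol on $(\boldsymbol u,\boldsymbol u-\boldsymbol y(X^*))$ classically, and output a sample from it.

For the analysis, fix an admissible $X$. Let $P(\boldsymbol u,\boldsymbol v)$ be the probability that the protocol's output on $(\boldsymbol u,\boldsymbol v)$ is a correct answer for $X$. This is the acceptance probability of a protocol with $c+1$ qubits. By (S.9), the Cauchy–Schwarz inequality and Parseval's identity,
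$$
\|\widehat F\|_1\le\big(\mathbb E\|a_{\boldsymbol u}\|^2\,\mathbb E\|b_{\boldsymbol v}\|^2\big)^{1/2}\le4^{c+1}\le e^S .
$$
The vector $\boldsymbol y(X)$ has profile $X$ except with probability $\binom n2/N\le0.005$, so $f(X)\ge0.745$. Our algorithm succeeds with probability $\mathbb Ef(X^*)$, which is at least $0.695$ by (3.1).

*(b)* By (S.9), the numbers $|G|^N\widehat F(\boldsymbol\theta)$ are the diagonal entries of $P$ in the orthonormal basis of characters. The sum of their absolute values is at most the trace norm of $P$, which is at most $|G|^N(\operatorname{rank}P)^{1/2}$. Thus (A2) holds with $S=\lceil c\rceil+\Lambda$. Output $1$ with probability $f(X^*)$. As in (a), this is correct with probability at least $0.695$.

*(c)* Take $G=\mathbb Z/100nM\mathbb Z$. Admissible integer entries are determined by their residues. Represent $\boldsymbol u,\boldsymbol v\in G^N$ by integers in $[0,100nM)$. Alice feeds the updates $+u_j$ to the streaming algorithm, Bob feeds the updates $-v_j$, and they exchange its memory in every pass. This protocol is defined on all pairs and uses at most $2ps$ qubits. The public random string is supplied by the prior entanglement.

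Let $\boldsymbol y$ be an admissible integer vector, let $\boldsymbol u$ be uniform, and put $\boldsymbol v=\boldsymbol u-\boldsymbol y$ in $G^N$. The stream ends at $\boldsymbol y$ unless a nonzero coordinate wraps around, which has probability at most $nM/(100nM)=0.01$. The argument of (a), with all updates reduced modulo $100nM$, gives success probability at least $0.685$.

*The random seed.* In each case the output depends only on the final vector in $G^N$ and on the random choices. We follow Newman (1991). By Hoeffding's inequality and a union bound over at most $|G|^N$ inputs, there is a fixed list of $O(N\log|G|)$ outcomes of the random choices such that a uniform member of the list loses at most $0.01$ in success probability on every input. Its index takes $O(\Lambda)$ bits, and the success probability remains above $2/3$. ∎

## References

Aaronson, S. and Ambainis, A. (2014). The need for structure in quantum speedups. *Theory of Computing*, 10.

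Aaronson, S. and Shi, Y. (2004). Quantum lower bounds for the collision and the element distinctness problems. *J. ACM*, 51.

Ada, A., Fawzi, O. and Kulkarni, R. (2017). On the spectral properties of symmetric functions. arXiv preprint.

Ai, Y., Hu, W., Li, Y. and Woodruff, D. P. (2016). New characterizations in turnstile streams with applications. *CCC*.

Alon, N., Matias, Y. and Szegedy, M. (1999). The space complexity of approximating the frequency moments. *J. Comput. System Sci.*, 58.

Błasiok, J., Braverman, V., Chestnut, S. R., Krauthgamer, R. and Yang, L. F. (2017). Streaming symmetric norms via measure concentration. *STOC*.

Braverman, V., Chestnut, S. R., Woodruff, D. P. and Yang, L. F. (2016). Streaming space complexity of nearly all functions of one variable on frequency vectors. *PODS*.

Braverman, V. and Ostrovsky, R. (2010). Zero-one frequency laws. *STOC*.

Cai, L., Xu, M. and Zhou, Z. (2026). Distributional change point analysis: high dimensionality, nonstationary dependence, and computational constraints. arXiv preprint.

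Chailloux, A. (2019). A note on the quantum query complexity of permutation symmetric functions. *ITCS*.

Charikar, M., Chen, K. and Farach-Colton, M. (2002). Finding frequent items in data streams. *ICALP*.

Chattopadhyay, A., Mande, N. S. and Sherif, S. (2020). The log-approximate-rank conjecture is false. *J. ACM*, 67.

Deville, J.-C. and Särndal, C.-E. (1992). Calibration estimators in survey sampling. *J. Amer. Statist. Assoc.*, 87.

Ghazi, B., Kamath, P. and Sudan, M. (2016). Communication complexity of permutation-invariant functions. *SODA*.

Girish, U., Raz, R. and Tal, A. (2021). Quantum versus randomized communication complexity, with efficient players. *ITCS*.

Grover, L. K. (1996). A fast quantum mechanical algorithm for database search. *STOC*.

Guan, Z., Huang, Y., Yao, P. and Ye, Z. (2024). Quantum and classical communication complexity of permutation-invariant functions. *STACS*.

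Hamoudi, Y. and Magniez, F. (2019). Quantum Chebyshev's inequality and applications. *ICALP*.

Indyk, P. and Woodruff, D. P. (2005). Optimal approximations of the frequency moments of data streams. *STOC*.

Jiang, C., Liu, Y. and Yu, H. (2026). Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. arXiv:2604.22052.

Kallaugher, J., Parekh, O. and Voronova, N. (2024). Exponential quantum space advantage for approximating maximum directed cut in the streaming model. *STOC*.

Kalyanasundaram, B. and Schnitger, G. (1992). The probabilistic communication complexity of set intersection. *SIAM J. Discrete Math.*, 5.

Khanna, S., Putterman, A. and Sudan, M. (2024). Code sparsification and its applications. *SODA*.

Langberg, M. and Schulman, L. J. (2010). Universal ε-approximators for integrals. *SODA*.

Li, Y., Nguyen, H. L. and Woodruff, D. P. (2014). Turnstile streaming algorithms might as well be linear sketches. *STOC*.

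Linial, N. and Shraibman, A. (2009). Lower bounds in communication complexity based on factorization norms. *Random Structures Algorithms*, 34.

Montanaro, A. (2016). The quantum complexity of approximating the frequency moments. *Quantum Inf. Comput.*, 16.

Nayak, A. (1999). Optimal lower bounds for quantum automata and random access codes. *FOCS*.

Newman, I. (1991). Private vs. common random bits in communication complexity. *Inform. Process. Lett.*, 39.

Nisan, N. and Wigderson, A. (1993). Rounds in communication complexity revisited. *SIAM J. Comput.*, 22.

Pettie, S. and Wang, D. (2025). A unified construction of streaming sketches via the Lévy–Khintchine representation theorem. arXiv:2410.17426.

Rivlin, T. J. and Cheney, E. W. (1966). A comparison of uniform approximations on an interval and a finite subset thereof. *SIAM J. Numer. Anal.*, 3.

Wang, D. (2025). Harmonic decomposition in data sketches. arXiv:2403.15366.

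Zhandry, M. (2012). How to construct quantum random functions. *FOCS*.
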